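\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbA}{\mathbb A}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbG}{\mathbb G}
\newcommand{\mbP}{\mathbb P}
\newcommand{\mbT}{\mathbb T}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Thom}{Th}
\DeclareMathOperator{\fib}{fib}
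\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\title{Elliptic genera and semisimple quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we relate the quantum cohomology of a smooth projective variety to its elliptic genus. Suppose that the first Chern class is divisible by $N$. After defining Gromov--Witten correlators twisted by an $N$-torsion line bundle on the source curve, we show that in genus $1$ they give a quantum deformation of the elliptic genus of level $N$. We then prove that, if the quantum cohomology is semisimple, the elliptic genus does not depend on the modular parameter and counts the primitive idempotents fixed by a natural symmetry of order $N$. No group action on the variety is needed. This gives new restrictions on the Chern and Betti numbers: for instance, a spin variety of complex dimension $4k+2$ with semisimple small quantum cohomology has signature zero. Finally, for projective varieties, we extend Hirzebruch's vanishing theorem from Hamiltonian circle actions to arbitrary loops of Hamiltonian diffeomorphisms.
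\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two integrable systems are attached to a cohomological field theory (CohFT): the Dubrovin--Zhang hierarchy and the double ramification hierarchy. The strong form of their equivalence, conjectured by Buryak, Dubrovin, Gu\'er\'e and Rossi in~\cite{BDGR18}, is now a theorem, with or without semisimplicity~\cite{BLS24,BSS25}; see~\cite{BR26} for a survey. Semisimplicity remains the hypothesis under which genus $0$ determines the whole theory~\cite{Tel12}. One would therefore like to know what it means for a target variety.\\

The known topological restrictions concern the Hodge numbers. A variety with semisimple quantum cohomology has only classes of type $(a,a)$ \cite{BM04,HMT09}, and for a Fano variety the cyclic grading of the quantum product restricts the Betti numbers~\cite{GLLX25}.\\

Our starting point is the genus $1$ computation of~\cite[Sections 8 and 10.2]{BDGR18}. There the first dispersive term of the hierarchy is governed by the quantum Euler class $\Delta$, and the Euler characteristic $\chi(X)$ appears as the genus $1$ class of the unit. We construct a twisted version of this part of the theory in which $\chi(X)$ is replaced by the elliptic genus $\Phi_N(X;\tau)$ of level $N$, for any $N\ge 2$ dividing $c_1(X)$.\\

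The main result is Theorem~\ref{theorem:main}. It implies that, {\it if the small quantum cohomology of $X$ is semisimple, then $\Phi_N(X;\tau)$ does not depend on $\tau$}. Its value is the number of primitive idempotents fixed by the natural action of $\mbZ/N\mbZ$. Every non-constant coefficient of the $q$-expansion of $\Phi_N$ thus gives a linear relation between the Chern numbers of $X$. Statements of this kind were obtained before from group actions, through the rigidity theorem of Witten, Bott--Taubes and Hirzebruch~\cite{Wit88,BT89,Hir88}. For example, Hirzebruch and Slodowy proved that the elliptic genus of level $2$ of a homogeneous spin manifold is constant~\cite{HS90}. In our theorem rational curves take the place of the group action.\\

The proof goes as follows. Given a line bundle $L$ on the source curve with $L^N\cong\cO$, we twist the deformation complex of stable maps by $L$. Since $N$ divides $c_1(X)$, the determinant of this complex hardly changes, and twisted differential forms can still be integrated in coherent cohomology. The resulting correlators are sections of torsion line bundles on a finite cover of the moduli space of curves. In genus $1$ and degree $0$ we get the elliptic genus. In genus at least $3$ the correlators without marked points are constant, because so are all regular functions on $\cM_g$. Degenerating the curve shows that adding a handle amounts to inserting $\Delta$, and this can be undone when $\Delta$ is invertible.\\

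Several ideas come from earlier work. Adding handles and inverting $\Delta$ is the method of Teleman~\cite{Tel12}. Our correlators are a version of those of Witten's half-twisted model~\cite{Wit92}, and integrals of the same type were introduced by Katz and Sharpe~\cite{KS06}. The computation in degree $0$ is close to Costello's description of the Witten genus~\cite{Cos10}. In physics the elliptic genus of a massive theory is expected to count vacua; see~\cite{Wit94,BEHT15} for computations in Landau--Ginzburg and gauge theories. We do not know of an earlier mathematical result deducing the constancy of an elliptic genus from quantum cohomology.\\

Let us also say what is not proved. The theorem is empty if $c_1(X)$ is primitive. It requires semisimplicity along the part of the Frobenius manifold fixed by $\mbZ/N\mbZ$, and semisimplicity at a generic point of the whole manifold is not enough for our argument. The contribution of the non-semisimple part is not computed.

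\subsection{Conventions}

We work over $\mbC$. Stacks, fibre products and functors are derived, and complexes are graded cohomologically. A {\it two-term complex} is a perfect complex of Tor-amplitude $[0,1]$. We denote by $\oM_{g,n}(X,\beta)$ the derived stack of stable maps. It is a proper quasi-smooth Deligne--Mumford stack, and its derived structure induces the usual obstruction theory~\cite{STV15}.

\section{Quantum cohomology and elliptic genera}

In this section we fix the notation and state the main theorem. Throughout the paper $X$ is a connected smooth projective variety of dimension $d$, and $N\ge 2$ is an integer dividing $c_1(X)$ in $H^2(X,\mbZ)$. We put $\zeta:=e^{2\pi i/N}$. Since $\Pic^0(X)$ is divisible, we can fix a line bundle $\cH$ with an isomorphism $\cH^N\cong\det T_X$.

\subsection{Quantum cohomology and its cyclic symmetry}

Let $t$ be the formal general element of $\bigoplus_{a\equiv 1\bmod N}H^{a,a}(X)$. Let $R$ be the ring of formal series in the coordinates of $t$ and in the Novikov variables $Q^\beta$, where $\beta$ runs over the effective curve classes modulo numerical equivalence. It is a domain, and we denote its field of fractions by $K$. Let $\QH:=H^*(X,\mbC)\otimes R$, with the big quantum product $*$ taken at the point $t$. Setting $t=0$ gives the small quantum product.

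An invariant $\langle\gamma_1,\ldots,\gamma_n\rangle_{0,\beta}$ with $\gamma_i\in H^{a_i,b_i}(X)$ vanishes unless
$$
\sum a_i=\sum b_i=d-3+n+c_1(X)\cdot\beta.
$$
Hence $\QH$ is graded by $a-b\in\mbZ$ and by $a\in\mbZ/N\mbZ$. The operator $\sigma$ that acts on $H^{a,b}(X)$ by $\zeta^a$ is thus an automorphism of the algebra $\QH$. Let
$$
I\subset\QH
$$
be the ideal generated by the subspaces $H^{a,b}(X)$ with $N\nmid a$. It is the ideal of the fixed locus of~$\sigma$.

The {\it quantum Euler class} $\Delta\in\QH$ is the image of the class of the diagonal of $X\times X$ under the quantum multiplication. The Poincar\'e pairing $(\Delta,\gamma)$ is the supertrace of $\gamma*$, and $\QH_K:=\QH\otimes_RK$ is semisimple if and only if $\Delta$ is invertible in it (see~\cite{Abr00}). In particular, $\QH_K$ is semisimple if the small quantum cohomology is. By the splitting axioms, the component in $H^0(\oM_{h,n+1})$ of the Gromov--Witten CohFT shifted to the point $t$ is
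\begin{equation}\label{eq:TQFT}
\gamma_0\otimes\cdots\otimes\gamma_n\mapsto(\gamma_0,\Delta^h*\gamma_1*\cdots*\gamma_n).
\end{equation}

\subsection{Elliptic genus of level $N$}

Let $\tau$ be a point of the upper half-plane and $q:=e^{2\pi i\tau}$. We use the following normalization of the elliptic genus of level $N$ (see~\cite{Hir88,HBJ92}):
$$
\Phi_N(X;\tau):=\chi\Big(X,\bigotimes_{n\ge 1}{\textstyle\bigwedge}_{-\zeta q^{n-1}}\Omega_X\otimes{\textstyle\bigwedge}_{-\zeta^{-1}q^n}T_X\otimes S_{q^n}\Omega_X\otimes S_{q^n}T_X\Big).
$$
Let $\theta(x)=\theta(x;\tau)$ be the odd Jacobi theta function, so that
$$
\theta(x+1)=-\theta(x),\qquad\theta(x+\tau)=-e^{-\pi i\tau-2\pi ix}\theta(x).
$$
If $x_1,\ldots,x_d$ are the Chern roots of $T_X$, then the Riemann--Roch theorem gives
\begin{equation}\label{eq:theta formula}
\Phi_N(X;\tau)=e^{\pi id/N}\int_X\prod_{j=1}^dx_j\frac{\theta(x_j+1/N)}{\theta(x_j)}.
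\end{equation}
Here we use that the integral does not change if all the $x_j$ inside the theta functions are rescaled by the same non-zero factor.

\subsection{Main theorem}

\begin{theorem}\label{theorem:main}
1) If $I_K=\QH_K$, then $\Phi_N(X;\tau)=0$.\\
2) If $\Delta$ is invertible in $\QH_K/I_K$, then $\Phi_N(X;\tau)$ does not depend on $\tau$:
$$
\Phi_N(X;\tau)=\sum_{a,b}(-1)^{a+b}\zeta^ah^{a,b}(X).
$$
3) If $\QH_K$ is semisimple, then $\Phi_N(X;\tau)$ is equal to the number of primitive idempotents of $\QH\otimes_R\overline K$ fixed by $\sigma$.
\end{theorem}

The proof is given in Section~\ref{section:proof}.

\section{Berezin integrals on quasi-smooth stacks}

In this section we explain how to integrate in coherent cohomology when the tangent complex is replaced by another complex with the same determinant. We also check that, for the tangent complex itself, this gives the integral over the virtual fundamental class.

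\subsection{Berezin map}

For a perfect complex $E$ of rank $r$ put
$$
\Det E:=(\det E)^{-1}[r],\qquad\cA^p(E):=\Sym^p(E^\vee[1])=({\textstyle\bigwedge^p}E^\vee)[p].
$$
The sum $\cA(E):=\bigoplus_{p\ge0}\cA^p(E)$ is a commutative algebra, contravariant in $E$. The functor $\Det$ is multiplicative on fibre sequences. If $E$ is a vector bundle, then $\cA^r(E)=\Det E$.

For a smooth projective variety $Y$ we have $H^j(Y,\cA^p(T_Y))=H^{p+j}(Y,\Omega^p_Y)$. We identify the sum of these groups with the ring $H^*(Y,\mbC)$ in such a way that the Atiyah class of a line bundle is its first Chern class.

\begin{lemma}\label{lemma:Berezin}
For two-term complexes $E$ of rank $r$ there is a morphism $b_E\colon\cA^r(E)\to\Det E$ that commutes with base change and is the identity for vector bundles. It has the following properties.\\
1) If $E=E_1\oplus E_2$ with ranks $r_1,r_2$, then $b_E$ is equal to $b_{E_1}\otimes b_{E_2}$ on $\cA^{r_1}(E_1)\otimes\cA^{r_2}(E_2)$ and vanishes on the other summands.\\
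2) Let $\nu\colon E\to W$ be a morphism to a vector bundle of rank $c$, and let $E':=\fib(\nu)$. Then the composition
$$
\cA^{r-c}(E)\otimes\Det W\xrightarrow{\ \cdot\nu^*\ }\cA^r(E)\xrightarrow{\ b_E\ }\Det E=\Det E'\otimes\Det W
$$
is equal to the restriction to $E'$ followed by $b_{E'}$.
\end{lemma}
\begin{proof}
For $r<0$ the source is zero, so let $r\ge 0$. The higher Artin stack of two-term complexes of rank $r$ has a smooth atlas formed by the affine spaces of matrices $\partial\colon\mbC^{r+s}\to\mbC^s$ (see~\cite{TV07}). On a smooth stack, a morphism from a complex concentrated in degrees $\le 0$ to a line bundle is the same as a morphism of sheaves from its $H^0$. Such a morphism is determined by its restriction to a dense open substack, and it extends from there as soon as it extends on an atlas.

We apply this to morphisms $\bigwedge^rE^\vee\to\det E^\vee$. The locus where $E$ is a vector bundle is dense. On the atlas the identity extends from this locus by the formula
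$$
\alpha\mapsto\alpha\wedge\partial^*e^1\wedge\cdots\wedge\partial^*e^s,
$$
where $e^1,\ldots,e^s$ are the coordinates on $\mbC^s$. This defines $b_E$.

The pairs $(E_1,E_2)$ and the triples $(E,W,\nu)$ are also parameterized by smooth stacks, so it is enough to check both properties at a generic point. We can assume that $r\ge c$ in part 2. At a generic point all the complexes are vector bundles and the statements are clear. The only exception is part 1 with $r_1<0$ or $r_2<0$. In that case $\partial$ is nowhere surjective, and the formula above gives $b_E=0$.
\end{proof}

\subsection{Traces}

Let $\pi\colon M\to B$ be a quasi-smooth morphism with Deligne--Mumford fibres. The relative dualizing complex $\pi^!\cO_B$ is a shifted line bundle. Its formation is compatible with base change and composition, and so is the trace $\pi_*\pi^!\cO_B\to\cO_B$ for proper $\pi$ (see~\cite{GR17}). The next lemma is well known. We include an argument because we need the compatibility with composition.

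\begin{lemma}\label{lemma:duality}
There are isomorphisms $\Det T_{M/B}\cong\pi^!\cO_B$, compatible with base change and composition, that coincide with the classical ones when $M$ and $B$ are smooth.
\end{lemma}
\begin{proof}
We have to trivialize the line bundle $P_\pi:=\pi^!\cO_B\otimes(\Det T_{M/B})^{-1}$. The deformation to the normal bundle~\cite[Section 1]{Kha19} is a functorial $\mbG_m$-equivariant quasi-smooth morphism $\widetilde\pi\colon M\times\mbA^1\to D_{M/B}$ over $\mbA^1$. Its fibre over $1$ is $\pi$, and its fibre over $0$ is the zero section of the vector bundle stack $T_{M/B}[1]$.

This zero section is a base change of the universal one, which is a morphism of smooth stacks. Hence $P_{\widetilde\pi}$ is equivariantly trivialized over $0$. An equivariant line bundle on $M\times\mbA^1$ that has weight zero over $0$ is canonically pulled back from $M$. We thus get a trivialization over $1$, compatible with base change. If $M$ and $B$ are smooth, then so is $D_{M/B}$, and we recover the classical trivialization.

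For a composition $M\to B\to B'$ the three trivializations differ by an invertible function on $M$. The composition $M\times\mbA^1\to D_{M/B}\to D_{M/B'}$ extends this function to an invariant function on $M\times\mbA^1$, so we may compute it over $0$. There the diagram is pulled back from the smooth stack of fibre sequences of two-term complexes, where the compatibility is classical.
\end{proof}

Suppose that $\pi$ is proper of relative virtual dimension $r$. Let $E$ be a two-term complex of rank $r$ on $M$, with an isomorphism
\begin{equation}\label{eq:orientation}
\Det E\cong\Det T_{M/B}\otimes\pi^*\Lambda
\end{equation}
for a line bundle $\Lambda$ on $B$. Composing $b_E$ with the trace we get the {\it Berezin integral}
$$
\int_{M/B,E}\colon H^0(M,\cA^r(E))\to H^0(B,\Lambda).
$$
We extend it by zero to the other groups $H^j(M,\cA^p(E))$. It commutes with base change. If $B$ is a point, we write $\int_{M,E}$. This integral is also defined for non-proper $M$, on classes with support in a proper closed substack. By part 1 of Lemma~\ref{lemma:Berezin}, it is multiplicative with respect to products of stacks.

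\subsection{Thom classes}

Let $i\colon Z\to M$ be a quasi-smooth closed immersion with normal bundle $W$ of rank $c$, so that $i^!\cO_M=(\Det W)^{-1}$. Let $E$ be a perfect complex on $M$ with a morphism $\nu\colon E|_Z\to W$ or, equivalently, $E\to i_*W$. The composition
$$
\cO_M\to i_*(\Det W\otimes i^!\cO_M)\xrightarrow{\ \nu^*\ }i_*i^!\cA^c(E)\to\cA^c(E)
$$
defines the {\it Thom class} $\Thom(\nu)\in H^0_Z(M,\cA^c(E))$. It commutes with base change and is natural in $E$.

The constructions above involve signs that depend only on ranks. We fix them by requiring that, for smooth projective $Z\subset M$ and $E=T_M$, the Berezin integral is the usual integral and the Thom class is the class of $Z$. Testing on products of projective spaces and their linear subspaces shows that no signs remain in the product formula or in the next lemma.

\begin{lemma}\label{lemma:Thom}
1) Suppose that $M$ is quasi-smooth, $Z$ is proper, and $E$ is a two-term complex with an isomorphism $\Det E\cong\Det T_M$. Equip $E_Z:=\fib(\nu)$ with the induced isomorphism $\Det E_Z\cong\Det T_Z$. Then
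$$
\int_{Z,E_Z}\alpha|_{E_Z}=\int_{M,E}\alpha\cdot\Thom(\nu),\qquad\alpha\in H^*(M,\cA(E)).
$$
2) Let $Z=\sum Z_j$ be a sum of virtual Cartier divisors. Suppose that $\nu\colon E\to\cO_Z(Z)$ is the sum of morphisms $\nu_j\colon E\to\cO_{Z_j}(Z_j)$ composed with the natural maps $\cO_{Z_j}(Z_j)\to\cO_Z(Z)$. Then $\Thom(\nu)=\sum\Thom(\nu_j)$ in the cohomology with support in $Z$.\\
3) If $Z$ is a virtual Cartier divisor and $\nu\colon T_M|_Z\to W$ is the natural map, then the image of $\Thom(\nu)$ in $H^0(M,\cA^1(T_M))$ is $c_1(\cO(Z))$.
\end{lemma}
\begin{proof}
Part 1 follows from part 2 of Lemma~\ref{lemma:Berezin}, the projection formula and Lemma~\ref{lemma:duality}.

For a divisor we have $\cO_Z(Z)=[\cO\to\cO(Z)]$, hence $\cA^1(\cO_Z(Z))=\cO_Z$. By the definition, $\Thom(\nu)$ is the pull-back by $\nu$ of the section $1$ of this complex, up to a universal sign. The map $\cO_{Z_j}(Z_j)\to\cO_Z(Z)$ induces on $\cA^1$ the restriction $\cO_Z\to\cO_{Z_j}$. This proves part 2.

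Part 3 is pulled back from $[\mbA^1/\mbG_m]$. The tangent complex of this stack is $[\cO\to\cO(Z)]$, and the section $1$ is its projection to $T_{B\mbG_m}=\cO[1]$, which is the Atiyah class.
\end{proof}

\subsection{Comparison with the virtual fundamental class}

\begin{proposition}\label{proposition:comparison}
Let $M$ be a proper quasi-smooth stack that admits a closed immersion into a smooth Deligne--Mumford stack $Y$ of finite type. If $\alpha$ is the pull-back of a cohomology class under a morphism from $M$ to a smooth projective variety, then
$$
\int_{M,T_M}\alpha=\int_{[M]^\vir}\alpha.
$$
\end{proposition}
\begin{proof}
In this proof every Berezin integral is taken with respect to the tangent complex. Let $W$ be the normal bundle of $M$ in $Y$, and let $c$ be its rank. Let $\mathfrak C\subset W$ be the normal cone of the classical truncation $M_{\mathrm{cl}}$, and let $\mathcal Q$ be the universal quotient bundle on $\mbP(W\oplus\cO)$. By~\cite{BF97}, the class $[M]^\vir$ is the push-forward of $c_c(\mathcal Q)\cap[\mbP(\mathfrak C\oplus 1)]$.

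Let $\widetilde Y$ be the derived blow-up of $Y\times\mbP^1$ along $M\times\{0\}$ (see~\cite[Section 4]{KR18}). It is proper over $Y\times\mbP^1$, and its fibre over $0$ is the sum of the exceptional divisor $\mbP(W\oplus\cO)$ and the blow-up of $Y$ along $M$. There is a quasi-smooth closed immersion $M\times\mbP^1\to\widetilde Y$. It misses the second divisor and meets the first one in the zero section $M\subset W$, which is the zero locus of a section of $\mathcal Q$.

Let $Y'$ be a resolution of the classical blow-up of $Y\times\mbP^1$ along $M_{\mathrm{cl}}\times\{0\}$. We choose it to be an isomorphism away from this locus, and such that the exceptional divisor pulls back to a divisor $\sum m_jY_j$ with smooth components. The stacks $Y_j$ are proper. The universal property of $\widetilde Y$ gives a proper morphism $Y'\to\widetilde Y$, and the cycle $\sum m_j[Y_j]$ pushes forward to $[\mbP(\mathfrak C\oplus1)]$.

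The stack $M':=Y'\times_{\widetilde Y}(M\times\mbP^1)$ is proper and quasi-smooth, and its fibre over $\infty$ is $M$. On $M'$ we have $\cO_{\mbP^1}(1)\cong\cO(\sum m_jY_j)$. Parts 1 and 3 of Lemma~\ref{lemma:Thom} give
$$
\int_M\alpha=\int_{M'}\alpha\cdot c_1(\cO_{\mbP^1}(1))=\sum_jm_j\int_{M'\times_{Y'}Y_j}\alpha.
$$
The stack $M'\times_{Y'}Y_j$ is the zero locus of a section of $\mathcal Q$ on $Y_j$. Its Thom class is pulled back from the class of the zero section in the smooth proper stack $\mbP_{Y_j}(\mathcal Q\oplus\cO)$, so it is equal to $c_c(\mathcal Q)$. Hence the last sum is $\sum m_j\int_{Y_j}\alpha\cdot c_c(\mathcal Q)=\int_{[M]^\vir}\alpha$.
\end{proof}

The proposition applies to $\oM_{g,n}(X,\beta)$. Indeed, an embedding $X\subset\mbP^l$ maps this stack to the smooth stack of pointed prestable curves with a line bundle. Over an open substack containing the image, the cohomology of the universal line bundle is represented by a complex of vector bundles $F^0\to F^1$. Then $\oM_{g,n}(X,\beta)$ is locally closed in the total space of $(F^0)^{\oplus(l+1)}$, and we take for $Y$ a suitable open substack of this total space. After a base change to an \'etale chart of the moduli space of curves, the same argument applies to the fibres of the stabilization maps.

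\section{Determinants twisted by a torsion line bundle}

In this section we construct the isomorphism of determinants that is needed in~\eqref{eq:orientation}. This is where the root $\cH$ is used.

\subsection{Nodal curves}

Consider a family of prestable curves $C$ with a line bundle $L$ and an isomorphism $L^N\cong\cO$. For a vector bundle $V$ and line bundles $A,A'$ on $C$ put
$$
\sD(V):=\Det R\Gamma(C,V),\qquad\Lambda:=\frac{\sD(L)}{\sD(\cO)},\qquad[A,A']:=\frac{\sD(A\otimes A')\,\sD(\cO)}{\sD(A)\,\sD(A')}.
$$
The line bundle $[A,A']$ is the inverse of the Deligne pairing. It is bimultiplicative, and $[A,\cO(x)]=A_x^{-1}$ for a section $x$ in the smooth locus (see~\cite{Del87} and~\cite[Chapter XIII]{ACG11}). In particular, $[A,L]^N=[A,L^N]$ is canonically trivial.

Multiplying the identities $\sD(A\otimes L^{k+1})=\sD(A\otimes L^k)\otimes\Lambda\otimes[A\otimes L^k,L]$ for $0\le k<N$, we get
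\begin{equation}\label{eq:telescope}
\cO\cong\Lambda^N\otimes\bigotimes_{k=0}^{N-1}[A\otimes L^k,L].
\end{equation}
The $N$-th power of this isomorphism, for $A=\cO$, is a canonical trivialization
\begin{equation}\label{eq:torsion}
\Lambda^{N^2}\cong\cO.
\end{equation}

\begin{lemma}\label{lemma:determinant}
For a vector bundle $V$ of rank $d$ with an isomorphism $\det V\cong H^N$ there is an isomorphism
$$
\delta_V\colon\sD(V\otimes L)\to\sD(V)\otimes\Lambda^d,
$$
compatible with base change and direct sums. Suppose that $C=C_1\cup C_2$ is glued at one point and that $L$, with the trivialization of $L^N$, is trivial on $C_2$. Then the normalization sequence identifies $\delta_V$ and~\eqref{eq:torsion} with the corresponding isomorphisms for $C_1$.
\end{lemma}
\begin{proof}
It is enough to work on the stack of all the data $(C,L,V,H)$, which is smooth. Locally on it $V$ has a full flag of subbundles. The multiplicativity of $\sD$ and of the pairing then gives
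\begin{equation}\label{eq:rank d}
\sD(V\otimes L)\cong\sD(V)\otimes\Lambda^d\otimes[\det V,L].
\end{equation}
This isomorphism does not depend on the flag. To see this on a given curve, write $L=\cO(\sum\pm x_j)$ with distinct smooth points $x_j$. The exact sequences of these points identify both $\sD(V\otimes L)\otimes\sD(V)^{-1}\otimes\Lambda^{-d}$ and $[\det V,L]$ with $\bigotimes_j(\det V_{x_j})^{\mp1}$. Then~\eqref{eq:rank d} becomes the identity, up to a sign that depends only on $d$ and on the number of points. Hence the local isomorphisms glue.

Now $[\det V,L]=[H,L]^N$ is trivial, and we obtain $\delta_V$. For the last statement choose all the points $x_j$ on $C_1$. Then none of the isomorphisms involves $C_2$.
\end{proof}

\subsection{Elliptic curves}

Let $C_\tau$ be the elliptic curve with $\Pic^0(C_\tau)=\mbC/(\mbZ+\tau\mbZ)$. Denote by $A_x$ the line bundle corresponding to $x\in\mbC$, and put $L_\tau:=A_{1/N}$. For a bundle $V$ of degree $0$ on $C_\tau$ the complex $R\Gamma(V)$ has rank $0$. Let
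$$
\vartheta(V):=b_{R\Gamma(V)}(1)\in\sD(V)
$$
be the determinant of its differential.

\begin{lemma}\label{lemma:theta}
Take $L=L_\tau$, $V=A_x$ and $H=A_{x/N}$. There is an element $\eps\in\Lambda$, independent of $x$, such that $\eps^{2N^2}=1$ and
$$
\delta_V\big(\vartheta(V\otimes L)\big)=\frac{\theta(x+1/N)}{\theta(x)}\,\vartheta(V)\otimes\eps.
$$
\end{lemma}
\begin{proof}
Since $[A_x,L]^N$ is trivial, the expression $\rho(x):=(\vartheta(A_x\otimes L)/\vartheta(A_x))^N$ is a rational function on $\Pic^0(C_\tau)$ with values in $\Lambda^N$. Its divisor is $N[-1/N]-N[0]$. The function $(\theta(x+1/N)/\theta(x))^N$ is elliptic and has the same divisor, so $\rho$ is the product of this function and a constant $\eps'\in\Lambda^N$.

The $N$-th power of~\eqref{eq:telescope} for $A=A_x$ does not depend on $x$, because $\Pic^0(C_\tau)$ is proper. Therefore $\prod_{k=0}^{N-1}\rho(x+k/N)=1$ in the trivialization~\eqref{eq:torsion}. As $\theta(x+1)=-\theta(x)$, this means that $(\eps')^N=(-1)^N$. It remains to take the $N$-th root.
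\end{proof}

\section{Twisted correlators}

In this section we define the twisted correlators, prove a splitting property for them and compute them in genus $1$ and degree $0$.

\subsection{Definition of the twisted correlators}\label{subsection:definition}

Let $2g-2+n>0$. Denote by $\cB_{g,n}$ the stack of stable curves of compact type $(C,p_1,\ldots,p_n)$ with a line bundle $L$ and an isomorphism $L^N\cong\cO_C$. It is a $\mu_N$-gerbe over a finite \'etale cover of $\cM^\ct_{g,n}$. For $m\ge 0$ and a curve class $\beta$ consider
$$
M:=\oM_{g,n+m}(X,\beta)\times_{\oM_{g,n}}\cB_{g,n}.
$$
The morphism $M\to\cB_{g,n}$ is proper and quasi-smooth, of relative virtual dimension $d(1-g)+c_1(X)\cdot\beta+m$.

Let $f\colon C'\to X$ be the universal stable map, with markings $p'_1,\ldots,p'_n,y_1,\ldots,y_m$, and let $c\colon C'\to C$ be the contraction. We write $L$ also for $c^*L$. Let $\Theta'$ and $\Theta$ be the relative tangent complexes of the pointed curves $C'$ and $C$, that is, the duals of the sheaves of differentials with logarithmic poles at the markings. Put
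$$
\mbT:=\cone(\Theta'\to f^*T_X),\qquad F_L:=R\Gamma(C',\mbT\otimes L),\qquad G_L:=R\Gamma(C,\Theta\otimes L)[1].
$$
Since $c_*\cO_{C'}=\cO_C$, the derivative of $c$ gives a morphism $c_*\Theta'\to\Theta$. It induces $F_L\to R\Gamma(C',\Theta'\otimes L)[1]\to G_L$, and we define
$$
E_L:=\fib(F_L\to G_L).
$$
If we replace $L$ by $\cO$, then $F_\cO$, $G_\cO$ and $E_\cO$ are the tangent complexes of $M$, of $\cB_{g,n}$ and of the morphism $M\to\cB_{g,n}$.

The bundle $L$ has degree $0$ on each component. By stability, a section of $\Theta'\otimes L$ vanishes on the components contracted by $f$. If it is killed by $df$, then it also vanishes on the other components. Hence $F_L$ is a two-term complex. In the same way $G_L$ is a vector bundle. Thus $E_L$ is a two-term complex of the same rank as $E_\cO$.

Let us compare their determinants. There is a fibre sequence
\begin{equation}\label{eq:two parts}
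R\Gamma(C',f^*T_X\otimes L)\to E_L\to R\Gamma(C,\cK\otimes L),\qquad\cK:=\cone(c_*\Theta'\to\Theta).
\end{equation}
The last term is pulled back from the smooth stack of prestable curves $C'$ over $\cB_{g,n}$. The support of $\cK$ is finite over this stack, so locally we can trivialize $L$ near the support. This gives an isomorphism
\begin{equation}\label{eq:curve part}
\Det R\Gamma(\cK\otimes L)\cong\Det R\Gamma(\cK)\otimes\bigotimes_{j=1}^mL_{y_j}^{-1}.
\end{equation}
It does not depend on the trivialization, because on the dense open substack where $c$ is an isomorphism $\cK$ is the sum of the tangent lines at the points $y_j$. To the first term of~\eqref{eq:two parts} we apply Lemma~\ref{lemma:determinant} with $H=f^*\cH$. Altogether,
\begin{equation}\label{eq:twisted orientation}
\Det E_L\cong\Det T_{M/\cB_{g,n}}\otimes\Lambda^d\otimes\bigotimes_{j=1}^mL_{y_j}^{-1}.
\end{equation}

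The restriction to a marking $p$ gives a morphism $E_L\to\ev_p^*T_X\otimes L_p$. So a class $\gamma\in H^{a,b}(X)$ defines a class
$$
\ev_p^*\gamma\in H^{b-a}(M,\cA^a(E_L)\otimes L_p^a).
$$
We insert $t$ at the points $y_j$. Its components have $a\equiv1\bmod N$, so the factors $L_{y_j}^a$ cancel the last factor in~\eqref{eq:twisted orientation}. For $\gamma_i\in H^{a_i,b_i}(X)$ we define the {\it twisted correlator}
$$
\langle\gamma_1,\ldots,\gamma_n\rangle^L_g:=\sum_{\beta,m}\frac{Q^\beta}{m!}\int_{M/\cB_{g,n},E_L}\prod_{i=1}^n\ev_{p'_i}^*\gamma_i\prod_{j=1}^m\ev_{y_j}^*t.
$$
Each coefficient of this series is a regular section on $\cB_{g,n}$ of the line bundle
\begin{equation}\label{eq:values}
\Lambda^d\otimes\bigotimes_{i=1}^nL_{p_i}^{a_i}.
\end{equation}
At a point of $\cB_{g,n}$ where $L$ is trivial, Proposition~\ref{proposition:comparison} shows that the twisted correlator is the Gromov--Witten invariant with a fixed source curve. It is then given by~\eqref{eq:TQFT}.

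\subsection{Splitting property}

\begin{proposition}\label{proposition:splitting}
Let $(C,L)$ be a point of $\cB_{h+1,n}$ such that $C=C_1\cup C_2$ has one node, $C_1$ has genus $1$, and $C_2$ has genus $h$ and contains all the markings. Suppose that $L$ is trivialized on $C_2$, compatibly with $L^N\cong\cO$. Then
$$
\langle\gamma_1,\ldots,\gamma_n\rangle^L_{h+1}\big|_C=\langle\Delta^h*\gamma_1*\cdots*\gamma_n\rangle^L_1\big|_{C_1},
$$
where $C_1$ is marked by the node.
\end{proposition}
\begin{proof}
Choose a smooth curve $B\to\cB_{h+1,n}$ and a point $0\in B$ mapping to $(C,L)$, such that the smoothing parameter $s$ of the node is a local coordinate at $0$. We shrink $B$ when necessary and trivialize the line bundle~\eqref{eq:values} on it. Fix $\beta$ and $m$. Let $M_B$ be the base change of $M$, let $M_0$ be its fibre over $0$, and let $\alpha$ be the product of the insertions. Note that $\alpha$ is restricted from $\cA(F_L)$.

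{\it Step 1: the special fibre}. Let $\fM_B$ be the stack of prestable curves $C'$ over $B$ whose components are labelled by their degrees with respect to an ample line bundle on $X$, the components of degree $0$ being stable (see~\cite{Cos06}). If the nodes of $C'$ that separate $C_1$ from $C_2$ have smoothing parameters $s_1,\ldots,s_k$, then
\begin{equation}\label{eq:product}
s=s_1\cdots s_k
\end{equation}
up to a unit. So $\fM_B$ is smooth and its fibre over $0$ is a reduced normal crossing divisor. Its components are smooth. They are indexed by the degree and the set of markings $y_j$ lying on the side of $C_1$, since these data are different for different nodes of the chain.

Pulling back, we write $M_0=\sum Z_j$ as a sum of virtual Cartier divisors. As in the proof of the usual splitting axiom~\cite{Beh97}, the disjoint union of the $Z_j$ is the disjoint union of the stacks
$$
M_1\times_XM_2
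$$
over all the splittings of $\beta$ and of the set of markings $y_j$. Here $M_1$ and $M_2$ are the fibres over $C_1$ and $C_2$ of the corresponding stacks from Section~\ref{subsection:definition}.

{\it Step 2: reduction to the components}. The tangent complex of a family of nodal curves has $H^1$ supported at the nodes, and this sheaf gives the normal bundles of the boundary divisors. Since $L$ is trivialized at the node of $C$, we obtain morphisms
$$
\nu_j\colon F_L\to\cO_{Z_j}(Z_j),\qquad\nu_B\colon G_L\to T_B|_0.
$$
The composition $\nu$ of $F_L\to G_L$ with the pull-back of $\nu_B$ takes values in $\cO_{M_0}(M_0)$. We claim that $\nu=\sum\nu_j$.

Both sides are induced by morphisms from the complex $R\Gamma(\Theta'\otimes L)[1]$ on $\fM_B$, which is concentrated in degrees $\le0$, to a sheaf. So they can be compared locally on $\fM_B$. Both morphisms factor through the restriction to the preimage of an \'etale neighbourhood of the node of $C$, on which $L$ is trivial. There the claim is the derivative of~\eqref{eq:product}.

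Since $\nu_B$ is surjective, we can choose $T_B\to G_L$ lifting the restriction $T_B\to T_B|_0$. Put $\widetilde E:=F_L\times_{G_L}T_B$. This two-term complex is an extension of $T_B$ by $E_L$, so~\eqref{eq:twisted orientation} identifies its determinant with that of $T_{M_B}$, up to the line bundles absorbed by $\alpha$. Let $E_j$ be the fibre of $\nu_j$ on $\widetilde E|_{Z_j}$. Parts 1 and 2 of Lemma~\ref{lemma:Thom} give
\begin{equation}\label{eq:sum}
\int_{M_0,E_L}\alpha=\int_{M_B,\widetilde E}\alpha\cdot\Thom(\nu)=\sum_j\int_{M_B,\widetilde E}\alpha\cdot\Thom(\nu_j)=\sum_j\int_{Z_j,E_j}\alpha.
\end{equation}

{\it Step 3: cutting the node}. Over $Z_j$ the curve $C'$ has a distinguished node. Let $C_1'$ and $C_2'$ be the two parts of $C'$, marked by this node, and let $\mbT_1,\mbT_2$ be their complexes $\mbT$. The fibre of the morphism from $\Theta'$ to the smoothing direction of the node is the sum of the tangent complexes of the pointed curves $C_1'$ and $C_2'$. Combining this with the normalization sequence for $f^*T_X$, we see that the fibre of the corresponding morphism from $\mbT$ is
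$$
\fib(\mbT_1\oplus\mbT_2\to T_X|_{\mathrm{node}}),
$$
where the arrow is the difference of the two evaluations.

These are statements about complexes on the curve, so we can tensor them by $L$ and take cohomology. The same argument on $C$ identifies the kernel of $\nu_B$ at $0$, which is isomorphic to $(G_L/T_B)|_0$, with the sum of the spaces $G_L$ for $C_1$ and $C_2$. As $L$ is trivial on $C_2$, we obtain
$$
E_j=\fib\big(E_L^{(1)}\oplus T_{M_2}\to T_X\big),
$$
where $E_L^{(1)}$ is the twisted complex on $M_1$.

The isomorphism~\eqref{eq:twisted orientation} for $C$ and the one for $C_1$ induce the same identification of $\Det E_j$. For the first term of~\eqref{eq:two parts} this is the last statement of Lemma~\ref{lemma:determinant}. For the last term, both isomorphisms~\eqref{eq:curve part} come from the same local trivialization of $L$.

We now apply part 1 of Lemma~\ref{lemma:Thom} to $M_1\times_XM_2\subset M_1\times M_2$. The Thom class is the pull-back of the class of the diagonal of $X\times X$. By the product formula, the terms of~\eqref{eq:sum} are the contractions, by the Poincar\'e pairing, of a twisted correlator on $C_1$ with an untwisted correlator on $C_2$. Summing over $\beta$ and $m$ and using~\eqref{eq:TQFT}, we get the proposition.
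\end{proof}

\subsection{Genus $1$ and degree $0$}

\begin{proposition}\label{proposition:degree zero}
There is a constant $\kappa\ne0$, independent of $\tau$, such that at the point $(C_\tau,L_\tau)$ of $\cB_{1,1}$ we have
$$
\langle1\rangle^L_1\big|_{Q=0,\,t=0}=\kappa\,\Phi_N(X;\tau)\,\eps^d,
$$
where $\eps$ is the element from Lemma~\ref{lemma:theta}.
\end{proposition}
\begin{proof}
The moduli space is the component $M$ of constant maps in the derived mapping stack $\Map(C_\tau,X)$. The left-hand side is the trace of the section
$$
\delta_{f^*T_X}\big(\vartheta(f^*T_X\otimes L)\big)\in H^0(M,\Det T_M)\otimes\Lambda^d.
$$

Let $\xi\in H^1(C_\tau,\cO)$ be the tangent vector $\partial/\partial x$ to $\Pic^0(C_\tau)$. It defines a morphism $C_\tau\to B\mbG_a$ that is an isomorphism on the cohomology of the structure sheaf. The induced morphism $\Map(B\mbG_a,X)\to M$ is an isomorphism on classical truncations and on tangent complexes, so it is an isomorphism. By~\cite{BN12},
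$$
\Map(B\mbG_a,X)=\Spec_X\cA(T_X),
$$
and the group $\mbG_m$ of automorphisms of $\mbG_a$ acts on $\cA^p(T_X)$ with weight $p$. In particular, $H^0(M,\cO)=\bigoplus_pH^{p,p}(X)$. This description of $M$, and hence of its trace, does not involve $\tau$.

Let $V$ be the pull-back of $T_X$ to $M$. The action of $\mbG_a$ on $V$ is given by an endomorphism $\mathbf x$ of weight $1$. It is the Atiyah class of $T_X$, up to a universal non-zero factor, and it vanishes on the classical truncation. We have $f^*T_X=\exp(\xi\mathbf x)$ and $T_M=[V\xrightarrow{\mathbf x}V]$. This presentation gives a generator $\varsigma$ of $\Det T_M$ of weight $-d$, such that $\vartheta(f^*T_X)=\det(\mathbf x)\,\varsigma$.

The trace $H^0(M,\Det T_M)\to\mbC$ is $\mbG_m$-invariant, and it is non-zero by Serre duality. Since $H^{d,d}(X)$ is one-dimensional, the trace of $\varphi\varsigma$ is equal to $\kappa'\int_X\varphi$ for all $\varphi\in H^0(M,\cO)$. Here $\kappa'\ne 0$ does not depend on $\tau$.

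The bundles $f^*T_X$ and $f^*\cH$ are pulled back from the quotient of the formal neighbourhood of $0$ in $\mathfrak{gl}_d$ by the group $\{(A,u)\in GL_d\times\mbG_m\mid\det A=u^N\}$. Hence the ratio of our section to $\varsigma$ is an invariant power series in $\mathbf x$ with coefficients in $\Lambda^d$. It is determined by its restriction to the diagonal matrices $\mathbf x=\mathrm{diag}(x_1,\ldots,x_d)$, where the bundle is $\bigoplus A_{x_j}$. By Lemma~\ref{lemma:theta}, this restriction is
$$
\eps^d\prod_{j=1}^dx_j\frac{\theta(x_j+1/N)}{\theta(x_j)}.
$$
Comparing with~\eqref{eq:theta formula}, we get the result.
\end{proof}

\section{Proof of the main theorem}\label{section:proof}

In this section we collect the properties of the genus $1$ correlator and deduce Theorem~\ref{theorem:main}.

The pairs $(C_\tau,L_\tau)$ define a holomorphic map from the upper half-plane to $\cB_{1,1}$. By~\eqref{eq:torsion}, we can choose along it a holomorphic frame $e$ of $\Lambda$ with $e^{N^2}=1$. For dimension reasons $\langle\gamma\rangle_1^L$ vanishes for $\gamma\in H^{a,b}(X)$ unless $N\mid a$, and in that case $L_p^a$ is canonically trivial. So we can define an $R$-linear map
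$$
\Tr_\tau\colon\QH\to R,\qquad\langle\gamma\rangle^L_1\big|_{(C_\tau,L_\tau)}=\Tr_\tau(\gamma)\,e^d.
$$

\begin{proposition}\label{proposition:trace}
For an arbitrary $X$ the map $\Tr_\tau$ has the following properties.\\
1) The constant term of $\Tr_\tau(1)$ is $\Phi_N(X;\tau)$ multiplied by a non-zero number independent of $\tau$.\\
2) We have $\Tr_\tau(I)=0$.\\
3) For $h\ge2$ the series $\Tr_\tau(\Delta^h)$ does not depend on $\tau$.
\end{proposition}
\begin{proof}
The element $\eps$ from Lemma~\ref{lemma:theta} depends continuously on $\tau$, and $\eps/e$ is a root of unity of order dividing $2N^2$. So $\eps/e$ is constant, and part 1 follows from Proposition~\ref{proposition:degree zero}.

For part 2 take $\gamma_1\in H^{a_1,b_1}(X)$ and $\gamma_2\in H^{a_2,b_2}(X)$ with $N\nmid a_2$. Fix the curve $C_\tau$, the bundle $L_\tau$ and the point $p_1$, and let $p_2$ move. This gives a morphism $C_\tau\to\cB_{1,2}$, under which the line bundle~\eqref{eq:values} pulls back to a bundle isomorphic to $L_\tau^{a_2}$. This bundle is non-trivial and has degree $0$, so it has no non-zero sections. Hence $\langle\gamma_1,\gamma_2\rangle^L_1$ vanishes on this family. At the point $p_2=p_1$ the curve is the union of $C_\tau$ and a rational curve carrying both markings. Proposition~\ref{proposition:splitting} gives $\Tr_\tau(\gamma_1*\gamma_2)=0$. Such products span $I$.

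For part 3 put $g:=h+1\ge3$. Every regular function on $\cM_g$ is constant, because the boundary of the Satake compactification has codimension at least $2$ (see~\cite[Chapter 2]{HM98}). Therefore every regular function on a finite \'etale cover of $\cM_g^\ct$, and hence on $\cB_{g,0}$, is locally constant. By~\eqref{eq:torsion}, this applies to the $N^2$-th power of each coefficient of $\langle\ \rangle^L_g$.

Now glue a fixed smooth curve of genus $h$ to $C_\tau$ and extend $L_\tau$ trivially. By Proposition~\ref{proposition:splitting} and Lemma~\ref{lemma:determinant}, the $N^2$-th power of each coefficient of $\Tr_\tau(\Delta^h)$ does not depend on $\tau$. These coefficients are continuous in $\tau$, so they are constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Extend $\Tr_\tau$ to a $K$-linear map $\QH_K/I_K\to K$. If $I_K=\QH_K$, then $\Tr_\tau(1)=0$, and part 1 of the theorem follows from part 1 of Proposition~\ref{proposition:trace}.

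If $\Delta$ is invertible in the finite-dimensional algebra $\QH_K/I_K$, then $\Delta^{-2}$ is a polynomial in $\Delta$. Hence $1\equiv\sum_{h\ge2}u_h\Delta^h\bmod I_K$, where the sum is finite and $u_h\in K$. So
$$
\Tr_\tau(1)=\sum_{h\ge2}u_h\Tr_\tau(\Delta^h)
$$
does not depend on $\tau$, and the same is true for $\Phi_N(X;\tau)$. Its value at $q=0$ is
$$
\sum_a(-\zeta)^a\chi(X,\Omega^a_X)=\sum_{a,b}(-1)^{a+b}\zeta^ah^{a,b}(X).
$$
This proves part 2.

If $\QH_K$ is semisimple, then $\Delta$ is invertible. There are no odd classes, because they would be nilpotent. So the last sum is the trace of $\sigma$. The primitive idempotents form a basis of $\QH\otimes_R\overline K$ permuted by $\sigma$, and part 3 follows.
\end{proof}

\section{Examples and applications}

In this section we spell out some consequences of Theorem~\ref{theorem:main} and show that its hypothesis cannot be dropped.

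\subsection{Chern numbers}

If $\QH_K$ is semisimple, then the coefficients of all the positive powers of $q$ in $\Phi_N(X;\tau)$ vanish. The first of these relations is the following.

\begin{corollary}
If $\QH_K$ is semisimple, then
$$
\sum_{a=0}^d(-\zeta)^a\big(\chi(X,\Omega^a_X\otimes T_X)-\zeta\,\chi(X,\Omega^a_X\otimes\Omega_X)\big)=0.
$$
\end{corollary}

For $X=\mbP^2$ and $N=3$ the sum is $(8+\zeta)-\zeta(1-\zeta)+\zeta^2(-1-8\zeta)$, which is indeed zero.

The same relations hold under a weaker assumption: it is enough that $0$ is a simple eigenvalue of the operator $c_1(X)*$. Indeed, $c_1(X)\in I$, so in this case $\QH_K/I_K$ is a quotient of a one-dimensional direct factor of $\QH_K$, in which $\Delta$ is invertible.

\subsection{Betti numbers}

Although the theorem is about the higher coefficients of $\Phi_N$, it also restricts the constant one.

\begin{lemma}\label{lemma:multiplier}
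We have $\Phi_N\big(X;\frac{\tau}{N\tau+1}\big)=e^{\pi id(N-1)/N}\,\Phi_N(X;\tau)$.
\end{lemma}
\begin{proof}
Put $w:=N\tau+1$ and $\tau':=\tau/w$. The function $\theta(x/w;\tau')$ is proportional to $e^{\pi iNx^2/w}\theta(x;\tau)$. Since $w/N=\tau+1/N$, we get
$$
\frac{\theta(x/w+1/N;\tau')}{\theta(x/w;\tau')}=e^{\pi i(2x+\tau+1/N)}\frac{\theta(x+\tau+1/N;\tau)}{\theta(x;\tau)}=-e^{-\pi i/N}\frac{\theta(x+1/N;\tau)}{\theta(x;\tau)}.
$$
It remains to use~\eqref{eq:theta formula} and the remark after it.
\end{proof}

\begin{corollary}\label{corollary:Betti}
Suppose that $\QH_K$ is semisimple and that $2N\nmid d(N-1)$. Then $\Phi_N(X;\tau)=0$ and
$$
\sum_{a=0}^d\zeta^a\,b_{2a}(X)=0.
$$
In particular, a smooth projective spin variety of complex dimension $4k+2$ with semisimple small quantum cohomology has signature zero.
\end{corollary}
\begin{proof}
The elliptic genus is constant, so it vanishes by Lemma~\ref{lemma:multiplier}. The classes of type $(a,b)$ with $a\ne b$ are nilpotent, hence $h^{a,b}(X)=0$ for $a\ne b$, and the constant term of $\Phi_N$ is the sum above. For $N=2$ and even $d$ this sum is the signature, by the Hodge index theorem.
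\end{proof}

If $N\nmid d$, the relation between the Betti numbers is elementary, because then $\Delta\in I$ and $\sigma$ has no fixed primitive idempotents. The new case is that of even $N$ and odd $d/N$.

\subsection{Invertible elements and Hamiltonian loops}

\begin{corollary}\label{corollary:invertible}
Let $R\to\mathbb F$ be a homomorphism to a field. Suppose that $\QH\otimes_R\mathbb F$ contains an invertible element all of whose components have degree congruent to $2k$ modulo $2N$, where $N\nmid k$. Then $\Phi_N(X;\tau)=0$. In particular, this holds if the quantum multiplication by $c_1(X)$ is invertible.
\end{corollary}
\begin{proof}
The components of type $(a,b)$ with $a\ne b$ are nilpotent. So the sum of the remaining components is invertible, and it belongs to the ideal generated by $I$. Thus $I$ spans $\QH\otimes_R\mathbb F$. The rank of a system of vectors can only drop under specialization, so $I_K=\QH_K$.
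\end{proof}

Fix a K\"ahler form on $X$. To a loop of Hamiltonian diffeomorphisms with Maslov index $k$, which is well defined modulo $N$, the Seidel representation assigns an invertible element of the small quantum cohomology over the Novikov field, of degree $\pm2k$ modulo $2N$ \cite{Sei97,McD00}. The symplectic and the algebraic quantum products coincide~\cite{Sie99}. So Corollary~\ref{corollary:invertible} gives the following result.

\begin{corollary}
If $X$ admits a loop of Hamiltonian diffeomorphisms whose Maslov index is not divisible by $N$, then $\Phi_N(X;\tau)=0$.
\end{corollary}

For a Hamiltonian circle action the Maslov index is, up to sign, the sum of the weights at a fixed point. In that case the statement is Hirzebruch's vanishing theorem~\cite{Hir88}.

\subsection{Two examples}

\begin{example}
{\bf (Grassmannians)}. The small quantum cohomology of $X=\mathrm{Gr}(k,n)$ is semisimple~\cite{Abr00}, and $N$ can be any divisor of $n$ greater than $1$. By Theorem~\ref{theorem:main}, $\Phi_N(X;\tau)$ is the value of the Gaussian binomial coefficient at $\zeta$. It is equal to $\binom{n/N}{k/N}$ if $N\mid k$, and to zero otherwise. In the first case $d=k(n-k)$ is divisible by $N^2$, in agreement with Corollary~\ref{corollary:Betti}.
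\end{example}

\begin{example}
{\bf (cubic fourfold)}. Let $X\subset\mbP^5$ be a smooth cubic and $N=3$. The constant term of $\Phi_3(X;\tau)$ is $3+3\zeta+21\zeta^2=18\zeta^2\ne0$. The factor in Lemma~\ref{lemma:multiplier} is different from $1$, so $\Phi_3(X;\tau)$ is not constant. Thus the conclusion of part 2 of Theorem~\ref{theorem:main} does not hold for all Fano varieties. By Proposition~\ref{proposition:trace}, the map $\Tr_\tau$, which carries the whole elliptic genus, is supported on the factor of the quantum cohomology where $c_1(X)*$ is nilpotent.
\end{example}

\end{document}
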